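# The Langlands spectral decomposition for loop groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decompose the space of square integrable functions on the arithmetic quotient of the symmetric space of a loop group. The orthogonal complement of the cusp forms is shown to be a direct integral of Eisenstein series induced from the discrete spectra of the Levi subgroups. At each non-zero unitary level, the parameters fill the fundamental alcove, and the Plancherel measure is Lebesgue measure on its faces. The proof treats the Casimir as a Schrödinger operator, with loop rotation as time. We also show that the cuspidal subspace is infinite dimensional and is spanned by Poincaré series attached to semi-stable characters.

## 1. Introduction

Let $G$ be a simply connected, simple Chevalley group and $\hat G$ Garland's central extension of $G(\mathbb R((t)))$ [G1]. Let $\hat K$ be its 'maximal compact' subgroup, $\hat\Gamma$ its group of integral loops, and $\mathbf D$ the degree derivation. For $r>0$ put
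$$X^r=\hat G\,e^{r\mathbf D}/\hat K .$$
Patnaik and Satpathy [PS] have described the ends of $\hat\Gamma\backslash X^r$, with automorphic forms in view. In finite dimensions, such a description is the starting point for Langlands' decomposition of $L^2$. In this paper we obtain that decomposition for loop groups. We show that:

a) $\hat\Gamma\backslash X^r$ carries a natural measure, and the center splits its $L^2$-space into spaces $L^2_\kappa=L^2_{\kappa,\rm cusp}\oplus L^2_{\kappa,\rm Eis}$, for $\kappa\in\mathbb R$;

b) for $\kappa\neq0$, the space $L^2_{\kappa,\rm Eis}$ satisfies a Plancherel theorem in terms of Eisenstein series; and

c) $L^2_{\kappa,\rm cusp}$ is the closed span of explicit Poincaré series.

### 1.1. The finite dimensional case

**1.1.1. Langlands' theorem.** Let $Y$ be the arithmetic locally symmetric space of $G$, and $Y_K$ that of the standard Levi subgroup of type $K$. Eisenstein series give a unitary isomorphism ([La], [MW, Ch. VI])
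$$L^2(Y)\cong\bigoplus_K L^2\big(\mathfrak a_K^+;\,L^2_{\rm disc}(Y_K)\big),\tag{1.1}$$
where $\mathfrak a_K^+$ is the positive chamber of unitary parameters. The proof moves a contour from the Godement range to the unitary axis, in a finite sum over the Weyl group.

### 1.2. The case of loop groups

**1.2.1. Basic setup.** Let $I$ be the set of affine simple roots. Each $K\subsetneq I$ determines an open face $F_K$ of the fundamental alcove and a finite dimensional locally symmetric space $Y_K$. An eigenfunction $\phi$ on $Y_K$ and a point $y\in F_K$ determine a plane wave $e_y(\phi)$ of level $\kappa$ (see (3.1)).

The real part of the parameter of $e_y(\phi)$ lies on the boundary of the Tits cone, where the series giving the constant terms of Eisenstein series stops converging. We therefore work with the family of its individual terms, which we call a *system* (§5.1). Systems can be paired with the data $f$ of pseudo-Eisenstein series $\theta f$ (§3.1).

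**1.2.2. The Plancherel theorem.** Let $\mathcal B_K$ be an orthonormal basis of $L^2_{\rm disc}(Y_K)$, each member of which has a single cuspidal support.

**Theorem.** *Let $r>0$ and $\kappa\in\mathbb R\setminus\{0\}$.*

1. *For $\phi\in\mathcal B_K$ and almost every $y\in F_K$, there is a unique tempered system $\mathbf E(\phi,y)$ with leading part $e_y(\phi)$.*
2. *The map sending $\theta f$ to the functions $y\mapsto\sum_{\phi\in\mathcal B_K}\langle f,\mathbf E(\phi,y)\rangle\phi$ extends to a unitary isomorphism*
$$L^2_{\kappa,\rm Eis}\ \cong\ \bigoplus_{K\subsetneq I}L^2\big(F_K;\,L^2_{\rm disc}(Y_K)\big).$$
*In particular,*
$$\|\theta f\|^2=\sum_{K\subsetneq I}\ \sum_{\phi\in\mathcal B_K}\int_{F_K}|\langle f,\mathbf E(\phi,y)\rangle|^2\,dy .$$
3. *For almost all $(\kappa,y)$, and for all of them if $\phi$ is cuspidal, $\mathbf E(\phi,y)$ is the term by term continuation of the constant terms of the Eisenstein series induced from $\phi$.*

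*Remark.* As $\kappa$ varies, the faces sweep out the positive chambers and their negatives. This is (1.1) with two changes. Both signs occur, as the Weyl group has no longest element. There is also no term $K=I$, so $\hat G$ has no residual spectrum.

**1.2.3. Example: $G=\mathrm{SL}_2$.** The alcove is an interval, and
$$L^2_{\kappa,\rm Eis}\cong L^2(0,1)\oplus L^2_{\rm disc}(\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H)^{\oplus2}.$$
Let $\xi$ be the completed zeta function. For $y$ in the open interval, the coefficients of $\mathbf E(1,y)$ are products of factors $\xi(i\kappa\beta(y))/\xi(1+i\kappa\beta(y))$ over affine roots $\beta$. These infinitely many coefficients all have modulus one.

**1.2.4. Cusp forms.** Semi-stable characters and their Poincaré series are defined in §7.1.

**Theorem.** *For all $r>0$ and $\kappa\in\mathbb R$, the space $L^2_{\kappa,\rm cusp}$ is the closed span of the Poincaré series attached to semi-stable characters. It is infinite dimensional.*

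**1.2.5. Relation to earlier work.** Garland introduced loop Eisenstein series, computed their constant terms, proved their convergence, and established Maass–Selberg relations [G2, G3, G4]. Liu [Li] treated number fields. Garland–Miller–Patnaik [GMP] proved that the series induced from cusp forms on $G$ are entire, following a function field result of Braverman–Kazhdan [BK]. Liu–Zhu [LZ] produced non-zero cusp forms by theta lifting. We know of no earlier Plancherel theorem, even for $G=\mathrm{SL}_2$.

Our proof uses Langlands' theorem for the Levi subgroups and replaces the calculus of residues by scattering theory as $r\to\infty$. Several ideas are borrowed.

- That the affine Casimir is a heat operator is familiar from character theory, see [EK].
- Wave operators are constructed by Cook's method [Co].
- Generalized eigenfunctions are bounded as in Bernstein [Be]. Scattering is used for Plancherel formulas in [SV] and [De].
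- Section 7 adapts the argument of Moy–Prasad [MP] for $p$-adic groups.

**1.2.6. Loose ends.** We do not treat the single level $\kappa=0$, which has measure zero. The $\mathbf E(\phi,y)$ are constructed only as systems, although their wave packets are $L^2$-functions. We also do not decompose $L^2_{\kappa,\rm cusp}$ further.

## 2. Loop groups and their ends

### 2.1. Basic constructions

**2.1.1. The alcove.** Let $\hat{\mathfrak h}$ be the extended Cartan subalgebra, $W$ the affine Weyl group, and $\rho$ the Weyl vector. The invariant form identifies $\hat{\mathfrak h}$ with its dual, and the central element $\mathbf c$ with the imaginary root $\delta$. The space $\mathcal A=\{\delta=1\}/\mathbb R\mathbf c$ is Euclidean, and a root $\beta$ is an affine function on it with linear part $\bar\beta$. Each $y\in\mathcal A_{\mathbb C}$ has a unique isotropic lift $\tilde y\in\hat{\mathfrak h}_{\mathbb C}$, and
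$$(\tilde y,\tilde h)=-\tfrac12(y-h)^2 .$$

The letters $J,K$ denote proper subsets of $I$. The roots in $J$ vanish on subspaces $\hat{\mathfrak h}_J\subset\hat{\mathfrak h}$ and $\mathcal A_J\subset\mathcal A$. The face $F_J\subset\mathcal A_J$ is where the other simple roots are positive. Let $\rho(J)$ be the projection of $\rho$ to the span of $J$. Let ${\rm Inv}(w)$ be the set of positive roots that $w$ makes negative.

**2.1.2. Horospherical coordinates.** Inversion identifies $X^r$ with the space used in [PS, §3], where our $\hat\Gamma$ is called $\hat\Gamma_0$. Let $P_J=L_J\hat U_J$ be the standard parabolic, $X_J$ the symmetric space of the derived group of $L_J$, and $\hat\Gamma_J=\hat\Gamma\cap P_J$. Then
$$X^r=\hat U_J\times X_J\times\hat{\mathfrak h}_J^r,\qquad \hat{\mathfrak h}^r_J=\hat{\mathfrak h}_J\cap\{\delta=r\}.$$
Write $H_J$ for the last coordinate, $H=H_\emptyset$, and $Y_J=\hat\Gamma_J\backslash X_J$. The compact quotient $(\hat\Gamma\cap\hat U_J)\backslash\hat U_J$ has an invariant probability measure $du$ [G2]. Put $Y_J^r=Y_J\times\hat{\mathfrak h}_J^r/\mathbb R\mathbf c$. Its points are written $(m,rh)$ with $h\in\mathcal A_J$.

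**2.1.3. The measure.**

**Lemma.** *There are a measure $dx$ on $\hat\Gamma\backslash X^r$ and invariant measures $dm$ on the $Y_J$ such that, for measurable $\varphi\ge0$ on $\hat\Gamma_J\backslash X^r$,*
$$\int\sum_{\gamma\in\hat\Gamma_J\backslash\hat\Gamma}\varphi(\gamma x)\,dx=\int\varphi\; e^{-2\rho(H_J)}\,du\,dm\,dH_J .$$

*Proof.* Call the measure on the right $d_Jx$. By the Iwasawa integration formula on $X_J$, it unfolds to $d_\emptyset x$ once $dm$ is suitably normalized. Taking $|J|=1$, the correspondence on $\hat\Gamma_\emptyset\backslash X^r$ defined by the Bruhat cell of a simple reflection preserves $d_\emptyset x$. Since $\hat\Gamma$ is transitive on rational Borel subgroups, the correspondence of any cell is a composite of these. Hence summation over $\hat\Gamma_\emptyset\backslash\hat\Gamma$ is symmetric for $d_\emptyset x$.

By [G3], the function $b(x)=e^{3\rho(H(x))}/\sum_\gamma e^{3\rho(H(\gamma x))}$ is well defined, and its translates sum to $1$. The image of $b\,d_\emptyset x$ is the required measure. ∎

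Let $L^2_\kappa$ consist of the functions $\Psi$ with $\Psi(xe^{z\mathbf c})=e^{(\rho(\mathbf c)+i\kappa)z}\Psi(x)$ that are square integrable modulo the center. Fourier analysis along the center gives $L^2(\hat\Gamma\backslash X^r)=\int^\oplus L^2_\kappa\,d\kappa$.

From now on, functions on $Y_J\times\hat{\mathfrak h}_J^r$ transform by $e^{i\kappa z}$ under the center. We treat them as sections over $Y_J^r$. Put
$$\theta_J\varphi(x)=\sum_{\gamma\in\hat\Gamma_J\backslash\hat\Gamma}(e^{\rho(H_J)}\varphi)(\gamma x).$$
The adjoint of $\theta_J$ is the normalized constant term $\Psi\mapsto\Psi_J$. For $J\subset K$, summing over $\hat\Gamma_J\backslash\hat\Gamma_K$ defines $\theta_J^K$, with $\theta_K\theta^K_J=\theta_J$. The space $L^2_{\kappa,\rm cusp}$ is defined by the vanishing of all $\Psi_J$, and $L^2_{\kappa,\rm Eis}$ is its orthogonal complement.

### 2.2. Two estimates

**2.2.1. A majorant.** Fix $m_0\in Y_K$. For $h\in\bar F_K$, let $d_h$ be the distance from $(m_0,rh)$ in $Y_K^r$.

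**Lemma.** *Given $r_0>0$, there are $C,N$ such that for all $r\ge r_0$,*
$$\big\|\theta_K|\varphi|\big\|\le Ce^{Nr}\sup\big(|\varphi|e^{Nd_h}\big).$$

*Proof.* Fix $h_0\in F_\emptyset$ and put $\varphi_0=e^{-N'd_{h_0}}$ on $Y_\emptyset^r$. A single term of $\theta_\emptyset^K\varphi_0$ dominates a multiple of $e^{-Nr-Nd_h}$ when $N$ is large. So it suffices to bound $\|\theta_\emptyset\varphi_0\|$ for some $N'$.

By Garland's Gindikin–Karpelevich formula [G2], the cell of $w$ contributes $c(w,\nu)e^{w\nu}$ to the constant term of $\theta_\emptyset e^\nu$, where
$$c(w,\nu)=\prod_{\beta\in{\rm Inv}(w)}\frac{\xi(\nu(\beta^\vee))}{\xi(1+\nu(\beta^\vee))}.\tag{2.1}$$
This holds whenever all these $\nu(\beta^\vee)$ exceed $1$. There is $c_1>1$ such that $c(w,\nu)\le1$ when they all exceed $c_1$.

The linear parts of the roots in ${\rm Inv}(w)$ are positive on $h_0-w^{-1}h_0$. We can therefore choose $\nu$, from a finite set independent of $w$, so that $\nu(\mathbf c)=0$, $\nu(h_0)=0$, and $\nu(\beta^\vee)>c_1$ on ${\rm Inv}(w)$. Take $N'$ larger than all the $|\nu|$, so that $\varphi_0\le e^\nu$.

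A reduced word for $w$ gives $\nu-w\nu=\sum_j\nu(\beta_j^\vee)\alpha_{i_j}$, with $\beta_j\in{\rm Inv}(w)$ and $\alpha_{i_j}$ simple. Hence $(w\nu)(h_0)\le-c\,\ell(w)$ for some $c>0$, and
$$\|\theta_\emptyset\varphi_0\|^2\le\sum_we^{-cr\ell(w)}\int e^{(|\nu|-N')d_{h_0}}.$$
This is bounded because $W$ has polynomial growth. ∎

**2.2.2. The ends.** Let $C\subset F_K$ be compact and convex. Let $d$ be a smoothing of the distance from $m_0$ on $Y_K$, with bounded first and second derivatives. Define a cutoff with values in $[0,1]$ by
$$\psi(m,rh)=\psi_1\big(d(m)/\epsilon r\big)\,\psi_2(h).$$
Here $\psi_1$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The function $\psi_2\in C_c^\infty(F_K)$ equals $1$ near $C$.

**Lemma.** *For $\epsilon$ small and $r$ large, $\theta_K$ is isometric on functions supported in ${\rm supp}\,\psi$.*

*Proof.* This is a form of Garland's theorem on parabolic transformations [G1, §21]. Suppose $x$ and $\gamma x$ lie over ${\rm supp}\,\psi$. We must show that $\gamma\in\hat\Gamma_K$. After translating by $\hat\Gamma_K$, we have $H-H_K=O(\epsilon r)$ at both points. So $\beta(H)\ge cr$ for positive real roots outside $L_K$, and $\beta(H)=O(\epsilon r)$ for the finitely many roots of $L_K$.

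Let $\gamma$ lie in the cell of $w$, and let $v_\rho$ be a primitive highest weight vector. Then $e^{-\rho(H(x))}=\|x^{-1}v_\rho\|$. The lowest component of $\gamma^{-1}v_\rho$ is integral, non-zero, and of weight $w^{-1}\rho$. Therefore
$$\rho(H(\gamma x))\le\rho(H(x))-\sum_{\beta\in{\rm Inv}(w)}\beta(H(x)).$$
Adding the same inequality for $\gamma^{-1}$ shows that ${\rm Inv}(w)$ contains only roots of $L_K$. ∎

### 2.3. Results from finite dimensions

Automorphic forms on $Y_K$ are spherical, and their cuspidal exponents are normalized by $\rho$. Let $\mathcal N_K$ be the nuclear Fréchet space of functions on $Y_K^r$ whose derivatives all decay faster than every exponential of the distance. We use the following facts.

- **(F1)** A continuous functional on $\mathcal N_K$ vanishes if all its cuspidal components vanish ([MW, §I.3], after smoothing by convolution).
- **(F2)** An automorphic form is a finite sum of forms with a single cuspidal support [MW, III.2.6].
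- **(F3)** On a Siegel set, an automorphic form $\phi$ and its derivatives satisfy, for every $A$,
$$|\phi|e^{-\rho(H)}\ll(1+|H|)^N\sum_{J,\mu}e^{{\rm Re}\,\mu(H_J)-A|H-H_J|},$$
where $\mu$ runs over the cuspidal exponents along $P_J$. For a maximal parabolic $Q$, the difference between $\phi$ and its constant term decays rapidly in the simple root of $Q$. The form is square integrable if and only if every ${\rm Re}\,\mu$ is negative on every edge of its positive chamber [MW, §§I.2, I.4].
- **(F4)** Square integrable forms have real cuspidal exponents, and (1.1) holds for $Y_K$ ([La], [MW, Chs. V–VI]).

## 3. Pseudo-Eisenstein series

In §§3–6 we fix $\kappa\neq0$.

### 3.1. The inner product formula

**3.1.1. Wave packets.** On $Y_K\times\hat{\mathfrak h}_K$, let $\Box_K$ be the sum of $\Delta_{Y_K}+|\rho(K)|^2$ and the flat Laplacian of the Lorentzian space $\hat{\mathfrak h}_K$. In null coordinates, and at level $\kappa$, it is a Schrödinger operator:
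$$\Box_K=2i\kappa\,\partial_r+\Delta_{Y^r_K}+|\rho(K)|^2.$$
Suppose $(\Delta_{Y_K}+|\rho(K)|^2)\phi=\lambda\phi$ and $y\in\mathcal A_{K,\mathbb C}$. Put
$$e_y(\phi)=\Big(\frac{|\kappa|}{2\pi}\Big)^{\frac12\dim\mathcal A_K}\phi(m)\,e^{\mu_y(H)},\qquad \mu_y=i\kappa\tilde y+\frac{i\lambda}{2\kappa}\delta.\tag{3.1}$$
Since $(\mu_y,\mu_y)=-\lambda$, we have $\Box_Ke_y(\phi)=0$.

Let $\mathcal H_K$ be the Hilbert space of $L^2$-solutions of $\Box_Ku=0$. By Fourier inversion, $g\mapsto[g]=\int e_y(g(y))\,dy$ embeds $L^2(\mathcal A_K;L^2_{\rm disc}(Y_K))$ isometrically in $\mathcal H_K$. Put
$$\mathcal D_K=L^2\big(F_K;L^2_{\rm disc}(Y_K)\big)\subset\mathcal H_K.$$

**3.1.2. Test functions.** Let $\mathcal S(\mathcal A_J)$ be the nuclear space of entire functions that are $O(e^{-A|y|})$ on $|{\rm Im}\,y|\le A$, for every $A$. Fix a pair $\chi=(p,\lambda)$. If $|J|=p$, let $\mathcal C_J$ be the finite dimensional space of cusp forms on $Y_J$ with eigenvalue $\lambda$ as above. Otherwise let $\mathcal C_J=0$. Put
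$$\mathcal S_\chi=\bigoplus_J\mathcal S(\mathcal A_J)\otimes\mathcal C_J,$$
and let $\mathcal S_{\chi,K}$ be the sum over $J\subset K$.

For $f$ in the $J$-th summand, $[f]$ decays faster than every exponential at each time $r$, and
$$\langle f(y),\phi\rangle=\langle[f],e_{\bar y}(\phi)\rangle_{Y_J^r}\qquad(y\in\mathcal A_{J,\mathbb C}).\tag{3.2}$$
Write $\theta f=\theta_J[f]$ and $\theta^Kf=\theta_J^K[f]$. The latter lies in $\mathcal N_K$ at each time.

**3.1.3. Proposition.**

1. *The constant terms $(\theta f)_K$ are weak solutions of $\Box_Ku=0$.*
2. *Series with different $\chi$ are orthogonal. For $f,g\in\mathcal S_\chi$ in the summands $J,J'$,*
$$\langle\theta f,\theta g\rangle=\sum_{wJ=J'}\int_{{\rm Im}\,y=v_w}\big\langle M(w,y)f(y),\,g(\overline{wy})\big\rangle\,dy.\tag{3.3}$$
*Here the $v_w$ lie in a finite set, and the intertwining operators $M(w,y)$ are uniformly bounded on these contours. In particular the inner product is independent of $r$.*
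3. *At each time, the $\theta f$ span a dense subspace of $L^2_{\kappa,\rm Eis}$.*

*Proof.* Let $wJ=J'$, and take $h\in F_J$, $h'\in F_{J'}$. The linear parts of the roots in ${\rm Inv}(w)$ are positive on $h-w^{-1}h'$, which is parallel to $\mathcal A_J$. So we can choose $v_w$ from a finite set such that $\nu={\rm Re}\,\mu_y-\rho(J)$ satisfies $\nu(\beta^\vee)>c_1$ on ${\rm Inv}(w)$. Cusp forms are bounded. By (2.1), the intertwining integral $M(w,y):\mathcal C_J\to\mathcal C_{J'}$ then converges and does not increase the sup norm.

The usual unfolding [MW, II.1.7] needs only the Bruhat decomposition and absolute convergence, which Lemma 2.2.1 supplies. It gives
$$(\theta f)_K=\sum_w\theta^K_{wJ}\Big(\int_{{\rm Im}\,y=v_w}e_{wy}\big(M(w,y)f(y)\big)\,dy\Big),$$
where $w$ is minimal in $W_Kw$ and $wJ\subset K$. The sum converges locally in $L^1$, locally uniformly in $r$, and each term is killed by $\Box_K$. This proves (1).

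The sum is empty if $|K|<|J|$. If $|K|=|J|$, we apply (3.2) and obtain (2). Finally, suppose $\Psi$ is orthogonal to all $\theta f$. By Lemma 2.2.1, $\Psi_K$ is a continuous functional on $\mathcal N_K$. It vanishes by (F1), which proves (3). ∎

Let $\mathcal H=\bigoplus_\chi\mathcal H_\chi$ be the completion for the form (3.3). Evaluation at any time $r$ identifies $\mathcal H$ with the space $L^2_{\kappa,\rm Eis}$ on $\hat\Gamma\backslash X^r$.

### 3.2. Multipliers

**3.2.1. On $\mathcal H_\chi$.** Let $\mathcal Z$ be the algebra of $W$-invariant trigonometric polynomials on $\mathcal A$, with $z^*(y)=\overline{z(\bar y)}$. It acts on $\mathcal S_\chi$ by multiplication. By (3.3), $z^*$ is adjoint to $z$, and $|\langle\theta zf,\theta f\rangle|\le C_f\sup|z|$, with the supremum taken over a fixed tube. Applying this to the powers of $z^*z$ and using Cauchy–Schwarz shows that $z$ is bounded. Hence
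$$\mathcal H_\chi=\int^\oplus\mathcal H_\zeta\,d\zeta$$
for a measure on a compact set of points $\zeta\in\mathcal A_{\mathbb C}/W$ with $\bar\zeta=\zeta$.

Let $Z_K$ be the set of $\zeta$ having a representative $y_0$ with ${\rm Re}\,y_0\in F_K$. The sets $Z_K$ partition $\mathcal A_{\mathbb C}/W$, and $y_0$ is unique up to $W_K$. So $W_K$-invariant functions define functions on $Z_K$. On the spectrum we have $\bar y_0\in W_Ky_0$.

**3.2.2. On $\mathcal H_K$.** In the same way, $W_K$-invariant multipliers act on each $\mathcal H_{K,\chi}$, the closure of $\theta^K\mathcal S_{\chi,K}$. They do so through a spectral measure on $\{y:\bar y\in W_Ky\}/W_K$. By (F4), the spectral subspace of $\{{\rm Re}\,y\in F_K\}$ is the $\chi$-part of $\mathcal D_K$.

## 4. Wave operators

### 4.1. Translation into an end

Fix $C$ and $\psi$ as in §2.2.2. Define $j_r:\mathcal H_K\to\mathcal H$ by letting $j_ru$ be the element equal to $\theta_K(\psi u)$ at time $r$. For large $r$, Lemma 2.2.2 gives $\langle j_ru,j_ru'\rangle=\langle\psi u,\psi u'\rangle_{Y_K^r}$.

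For $h\in C$, define a unitary operator on $\mathcal H_K$ by $T_su(m,H)=u(m,H-s\tilde h)$. On $\mathcal S_{\chi,K}$ it corresponds to multiplication by
$$t_s(y)=\exp\Big(\frac{i\kappa s}2(y-h)^2-\frac{i\lambda s}{2\kappa}\Big).$$
At time $s$, the function $T_s\theta^Kf$ is a fixed rapidly decreasing function, translated to $(m_0,sh)$. On the support of $1-\psi$ we have $d_h\ge cs$. So Lemma 2.2.1 gives, for every $A$ and uniformly in $h\in C$,
$$\|\theta T_sf-j_sT_s\theta^Kf\|=O(e^{-As}).\tag{4.1}$$
In particular
$$\lim_{s\to\infty}\|\theta T_sf\|=\|\theta^Kf\|.\tag{4.2}$$

### 4.2. On the operators $\Omega_K$

**Proposition.** *There is an isometry $\Omega_K:\mathcal D_K\to\mathcal H$ with the following properties.*

1. *For $f\in\mathcal S_{\chi,K}$ and $u\in\mathcal D_K$, we have $\langle\theta T_sf,\Omega_KT_su\rangle\to\langle\theta^Kf,u\rangle$ as $s\to\infty$.*
2. *$\Omega_K$ preserves $\chi$-parts and commutes with $\mathcal Z$.*

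*Proof. Step 1: existence.* Let $\varphi$ be smooth and supported in ${\rm supp}\,\psi$. By Proposition 3.1.3(1),
$$\frac d{dr}\langle\theta f,\theta_K\varphi\rangle=\Big\langle\theta f,\theta_K\Big(\frac{\Box_K\varphi}{2i\kappa}\Big)\Big\rangle .$$
The $\theta f$ are dense in $\mathcal H$. So for a smooth solution $u$ and large $r<r'$,
$$\|j_{r'}u-j_ru\|\le\frac1{2|\kappa|}\int_r^{r'}\big\|[\Box_K,\psi]u\big\|_{Y_K^t}\,dt.\tag{4.3}$$

Take $u=[\phi g]$, where $\phi$ is a square integrable automorphic eigenform and $g\in C_c^\infty(F_K)$. Enlarge $C$ to contain ${\rm supp}\,g$. Let $0\le s\le t$. At the point $(m,th')$, the solution $T_su$ is $\phi(m)$ times an oscillatory integral in $y$, whose phase has gradient
$$\kappa t\Big(h'-\frac st\,h-\big(1-\frac st\big)y\Big).$$
Since $C$ is convex, integration by parts bounds this integral and its derivatives by $O((t\,{\rm dist}(h',C))^{-A})$ outside a neighbourhood of $C$, uniformly in $s$. By (F3), the $L^2$-norms of $\phi$ and $\nabla\phi$ on $\{d\ge\epsilon t\}$ are exponentially small.

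Thus the integrand in (4.3), applied to $T_su$, is $O(t^{-A})$. It follows that $\Omega_Ku=\lim j_ru$ exists and that
$$\|\Omega_KT_su-j_sT_su\|\to0 .$$
We also have $\|(1-\psi)u\|\to0$. So the limit is independent of the cutoff and is isometric in $u$, and it extends to $\mathcal D_K$. Together with (4.1), the last display proves (1) for these $u$. The general case follows by density.

*Step 2: equivariance.* Let $u$ lie in the $\chi$-part of $\mathcal D_K$. We may assume it is supported in the interior of $C$ and takes values in one eigenspace, with eigenvalue $\lambda'$. Choose a smooth $g_1$ with $0\le g_1\le1$, supported in the interior of $C$ and equal to $1$ on ${\rm supp}\,u$. By Fourier inversion, for $y\in\mathcal A_K$,
$$g_1(y)=\int_{\mathcal A_K}b_s(h)\,e^{i\kappa s(y-h)^2/2}\,dh .$$
Here $b_s$ is polynomially bounded in $s$, and its $L^1$-norm outside $C$ tends to zero as in Step 1.

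Put $G_s=\int_Cb_s(h)T_s\,dh$, recalling that $T_s$ depends on $h$. This operator preserves $\mathcal S_{\chi,K}$ and commutes with $\mathcal Z$. On $\mathcal H_K$ it has norm at most $1+o(1)$, and $G_su=e^{-i\lambda's/2\kappa}u+o(1)$. Integrating (4.1) gives $\theta G_sf=j_sG_s\theta^Kf+o(1)$. Therefore
$$\limsup_{s\to\infty}\big\|e^{i\lambda's/2\kappa}\,\theta G_sf-\Omega_Ku\big\|\le\|\theta^Kf-u\|.$$
The same holds for the pair $(zf,zu)$, with $z\in\mathcal Z$. Letting $\theta^Kf$ tend to $u$ proves (2). ∎

## 5. Systems of constant terms

### 5.1. Definitions

Fix $r$ and $\chi$. A *term of type* $(J,y)$, for $y\in\mathcal A_{J,\mathbb C}$, is a sum of products of polynomials on $\mathcal A_J$ with functions $e_y(\phi)$, $\phi\in\mathcal C_J$.

A *system* with parameter $\zeta\in\mathcal A_{\mathbb C}/W$ is a family $\mathbf E=(E_{J,y})$ of terms, with $y$ above $\zeta$, subject to the following condition. For every $K$ and every $W_K$-orbit $O$, there is an automorphic form on $Y_K^r$ whose cuspidal component along each $J\subset K$ is $\sum_{y\in O}E_{J,y}$.

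We put $\langle f,\mathbf E\rangle=\sum\langle[f],E_{J,y}\rangle$ when this converges. The system is *tempered* if ${\rm Re}\,\mu_y\le0$ on $\bar F_J$ whenever $E_{J,y}\ne0$. Its *leading part* consists of the terms with ${\rm Re}\,y\in\bar F_J$. If $\zeta\in Z_K$, these belong to a single $W_K$-orbit, so they form an automorphic form on $Y_K^r$.

### 5.2. A uniqueness theorem

**5.2.1. An auxiliary result.** The following is a form of the Maass–Selberg relation.

**Lemma.** *Let $\phi$ be an automorphic form on $Y_K$ with $(\Delta-\lambda_0)\phi=0$ and $\lambda_0\in\mathbb R$. Fix a maximal parabolic $Q$ and a real $\tau\ne0$. Suppose every exponent of $\phi$ has negative real part on every edge, except that it may equal $i\tau$ on the unit vector of the edge of $Q$. Then $\phi$ is square integrable.*

*Proof.* Let $s$ be the coordinate along this edge. The normalized constant term along $Q$ is $e^{i\tau s}\phi_1$ plus terms decaying exponentially in $s$. Here $\phi_1$ is a polynomial in $s$, with square integrable coefficients by (F3). The Laplacian of the Levi is self-adjoint, so the eigenvalue equation gives $\phi_1''+2i\tau\phi_1'=0$. Hence $\phi_1$ is independent of $s$.

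Call a function *small* if it and its first two derivatives are in $L^2$ with an exponentially growing weight. Let $b(s)$ be a smooth step from $0$ to $1$, located far out, and put
$$u=b(s)\,\psi_1\big(d(m)/\epsilon s\big)\,e^{i\tau s}\phi_1(m).$$
For small $\epsilon$, the support of $u$ embeds in $Y_K$, as in Lemma 2.2.2. By (F3), $\phi-u$ is small, and $\phi$ is square integrable against every exponentially decaying weight.

By the symmetry of $\Delta$, the quantity ${\rm Im}\,\langle(\Delta-\lambda_0)u,u\rangle$ is unchanged when a small function is added to $u$. It therefore vanishes. Computing it on the cylinder attached to $Q$, we may drop the factor $\psi_1$ for the same reason. This gives
$$0=\|\phi_1\|^2\,{\rm Im}\int(b''+2i\tau b')\,b\,ds=\tau\|\phi_1\|^2 .$$
So $\phi_1=0$, and (F3) applies. ∎

**5.2.2. Theorem.** *A tempered system with zero leading part is zero.*

*Proof.* Let $\mathbf E\ne0$ be tempered, and fix $y=y_1+iy_2$ above its parameter. Call $w^{-1}F_J$ a *cell* if $wy\in\mathcal A_{J,\mathbb C}$ and $E_{J,wy}\ne0$. Let $\Sigma\subset\mathcal A$ be the union of the closed cells. We must show that $y_1\in\Sigma$. The affine function
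$$a(h)={\rm Re}\,\mu_y(\tilde h)=\kappa\,(y_2,\,y_1-h)$$
is at most $0$ on $\Sigma$.

Each facet $\sigma=w^{-1}F_K\subset\Sigma$ carries a non-zero automorphic form, the one attached to the orbit $W_Kwy$. Fixing the flat variable suitably, we get a non-zero form $\phi_\sigma$ on $Y_K$. Its exponents come from the cells whose closures contain $\sigma$. Suppose $a$ is constant on $\sigma$. Then the real part of an exponent along an edge has the sign of $a(v)-a(\sigma)$, where $v$ is the corresponding vertex of the cell. The imaginary part is $\kappa$ times the component of $y_1$ normal to the span of $\sigma$.

*Step 1: peaks.* The function $a$ has only finitely many increments along edges of alcoves. Choose a vertex of $\Sigma$ at which its value $a_0$ is closer to $\sup_\Sigma a$ than every positive increment. Among the facets of $\Sigma$ on which $a\equiv a_0$, call those of largest dimension *peaks*.

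Let $\sigma$ be a peak. In every closed cell containing $\sigma$, the vertices outside $\bar\sigma$ have $a<a_0$. By (F3), $\phi_\sigma$ is square integrable. By (F4), its exponents are real. Hence $y_1$ lies in the affine span of every peak.

*Step 2: moving towards $y_1$.* Choose a peak $\sigma$ that is strictly separated from $y_1$ by the fewest root hyperplanes. Suppose $y_1\notin\bar\sigma$. Then, within the span of $\sigma$, some face $\sigma'$ of codimension one separates $\sigma$ from $y_1$.

Any peak having $\sigma'$ as a face spans a space containing $\sigma'$ and $y_1$. It is therefore $\sigma$ or the neighbour of $\sigma$ across $\sigma'$. The neighbour is separated from $y_1$ by fewer hyperplanes, so it is not a peak.

It follows that the exponents of $\phi_{\sigma'}$ satisfy the hypothesis of Lemma 5.2.1, with the edge of $Q$ pointing into $\sigma$. The form is a generalized eigenfunction of $\Delta$. Its eigenvalue $\lambda_0$ is real, because $y_2$ is orthogonal to the span of $\sigma$, which contains $y_1$. Applying a power of $\Delta-\lambda_0$, we obtain a non-zero eigenfunction, which is square integrable by the lemma. Its exponents are not real, since $y_1$ is not in the span of $\sigma'$. This contradicts (F4). ∎

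## 6. Proof of the Plancherel theorem

### 6.1. Generalized eigenfunctions

We use the Gelfand–Kostyuchenko theorem (see [Be, §1]). It states that a continuous map from a nuclear Fréchet space to $\int^\oplus\mathcal H_\zeta\,d\zeta$ is given by continuous maps to the $\mathcal H_\zeta$, unique for almost all $\zeta$. Applied to $\theta$, it gives maps $E_\zeta:\mathcal S_\chi\to\mathcal H_\zeta$ with $E_\zeta(zf)=z(\zeta)E_\zeta(f)$.

**Lemma.** *The following hold for almost every $\zeta$.*

1. *$E_\zeta=\sum_{J,y}E_\zeta^{J,y}$, summed over $y$ above $\zeta$. Each $E^{J,y}_\zeta$ is a combination of derivatives at $y$, of bounded order and with coefficients $O(e^{C|y|})$.*
2. *For each $v\in\mathcal H_\zeta$, there is a tempered system $\mathbf E$ with $\langle E_\zeta f,v\rangle=\langle f,\mathbf E\rangle$ for all $f$.*

*Proof.* (1) Choose roots $\beta_j$ that form coordinates on $\mathcal A_J$. Each $q_j=e^{2\pi i\beta_j}$ is integral over $\mathcal Z$. So $E_\zeta$ kills $p_j(q_j)\mathcal S(\mathcal A_J)\otimes\mathcal C_J$ for some monic polynomials $p_j$.

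In one variable, taking jets at the zeros of $p(q)$ maps $\mathcal S$ onto the sequences that decay faster than every exponential, with kernel $p(q)\mathcal S$. A continuous section is built from translates of Gaussians times $p(q)/(y-y')^k$. Taking tensor products gives (1). It also shows that a jet at one point can be prescribed with all the other jets zero.

(2) By (3.2), $\langle E^{J,y}_\zeta f,v\rangle$ is the pairing of $[f]$ with a term of type $(J,\bar y)$. We first show that these terms form a system.

Apply the Gelfand–Kostyuchenko theorem to $\theta_K$ on $\mathcal N_K$, followed by projection to $\mathcal H_\chi$. We get a continuous functional $\Phi$ on $\mathcal N_K$ whose cuspidal components are the sums of our terms. Their infinitesimal characters lie in finitely many cosets of a lattice. Given a finite $W_K$-stable set of these, there is a $W_K$-invariant Paley–Wiener function that equals $1$ to high order on the set and vanishes to high order at the rest. It is built from products of sines, as in (1).

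Convolve $\Phi$ with the corresponding compactly supported spherical function. The result has uniform moderate growth and only finitely many terms. By (F1), an ideal of finite codimension in the invariant differential operators kills it, so it is an automorphic form. Now (F2) separates the $W_K$-orbits of $y$.

For temperedness, take $h\in F_J$. By (4.2) and uniform boundedness, $f\mapsto(n^{-1}\theta T_nf)_{n\ge1}$ is continuous from $\mathcal S_{\chi,J}$ to $\ell^2(\mathcal H_\chi)$. Hence, for almost all $\zeta$, we have $\|E_\zeta T_nf\|=O(n)$ for every $f$.

Suppose $E^{J,y}_\zeta\neq0$. Choose $f$ with zero jets at the other points, and with the highest order of vanishing at $y$ for which $E_\zeta f\ne0$. Then $E_\zeta T_nf=t_n(y)E_\zeta f$, so $|t_1(y)|\le1$. This says that ${\rm Re}\,\mu_{\bar y}(\tilde h)\le0$. Letting $h$ run over a countable dense set completes the proof. ∎

### 6.2. Completeness

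**6.2.1. Extracting the leading part.** Fix $K$ and $h\in F_K$. For $\zeta\in Z_K$, with representative $y_0$ as in §3.2.1, let $E^0_\zeta$ be the sum of the $E_\zeta^{J,y}$ with $y\in W_Ky_0$. The map $\mathcal A_{\mathbb C}/W_K\to\mathcal A_{\mathbb C}/W$ is a local isomorphism at $y_0$. So, for every $W_K$-invariant multiplier $q$,
$$E^0_\zeta(qf)=q(y_0)E^0_\zeta(f).\tag{6.1}$$
Note also that $|t_s(y_0)|=1$. For $f\in\mathcal S_{\chi,K}$, Lemma 6.1 now gives
$$t_s(y_0)^{-1}E_\zeta(T_sf)=E^0_\zeta f+\sum_{y\notin W_Ky_0}p_y(s)\,e^{s\omega_y}.$$
The $p_y$ are polynomials of bounded degree with summable coefficients. Temperedness gives ${\rm Re}\,\omega_y\le0$ whenever $p_y\neq0$. Moreover
$${\rm Im}\,\omega_y=\tfrac\kappa2\big(|{\rm Re}\,y-h|^2-|{\rm Re}\,y_0-h|^2\big).$$
This is bounded away from zero, because ${\rm Re}\,y_0$ is the unique point of its $W$-orbit closest to $h$. So the Abel means $\epsilon\int_0^\infty e^{-\epsilon s}(\cdot)\,ds$ of the left side tend to $E^0_\zeta f$ as $\epsilon\to0$.

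Let $\mathcal H_\chi(Z_K)$ be the spectral subspace of $Z_K$. By (4.2), these means have norm at most $\|\theta^Kf\|+o(1)$ in it. Bounded sequences that converge almost everywhere converge weakly. Therefore
$$\Lambda_K(\theta^Kf)=(E^0_\zeta f)_{\zeta\in Z_K}$$
defines a contraction $\Lambda_K:\mathcal H_{K,\chi}\to\mathcal H_\chi(Z_K)$, and $\Lambda_K(\theta^Kf)$ is the weak limit of the Abel means. By (6.1), $\Lambda_K$ intertwines the spectral measures. By §3.2.2, it vanishes on the orthogonal complement of $\mathcal D_K$.

**6.2.2. Comparison with $\Omega_K$.** Let $u$ lie in the $\chi$-part of $\mathcal D_K$. Proposition 4.2(2) shows that $\Omega_Ku\in\mathcal H_\chi(Z_K)$ and $\Omega_KT_su=t_s(y_0)\Omega_Ku$. Taking Abel means in Proposition 4.2(1) gives
$$\langle\Lambda_K\theta^Kf,\Omega_Ku\rangle=\langle\theta^Kf,u\rangle .$$
Hence $\langle\Lambda_Ku,\Omega_Ku\rangle=\|u\|^2$. Since $\Lambda_K$ is a contraction and $\Omega_K$ is an isometry, $\Lambda_Ku=\Omega_Ku$.

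**6.2.3. Surjectivity.** Suppose $v\in\mathcal H_\chi(Z_K)$ is orthogonal to the image of $\Omega_K$. This image equals that of $\Lambda_K$, and it is stable under $\mathcal Z$. So for almost all $\zeta$ we have $\langle E^0_\zeta f,v(\zeta)\rangle=0$ for all $f$. The tempered system attached to $v(\zeta)$ thus has zero leading part, and it vanishes by Theorem 5.2.2. Hence $v$ is orthogonal to every $\theta f$, and $v=0$.

Since the $Z_K$ partition the spectrum, $\bigoplus_K\Omega_K:\bigoplus_K\mathcal D_K\to\mathcal H$ is unitary.

### 6.3. Identification with Eisenstein series

**6.3.1. Proof of Theorem 1.2.2(1)–(2).** Use $\Omega_K$ to realize the direct integral over $Z_K$. By Lemma 6.1, for almost every $y\in F_K$ the functional $f\mapsto\langle(\Omega_K^*\theta f)(y),\phi\rangle$ is given by a tempered system $\mathbf E(\phi,y)$. Its leading part pairs with $f\in\mathcal S_{\chi,K}$ to give
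$$\big\langle(\Omega_K^*\Lambda_K\theta^Kf)(y),\phi\big\rangle=\langle\theta^Kf,e_y(\phi)\rangle,$$
since $\Omega_K^*\Lambda_K$ is the projection onto $\mathcal D_K$. So the leading part is $e_y(\phi)$. Uniqueness is Theorem 5.2.2, and the map in part (2) is $\bigoplus\Omega_K^*$. ∎

**6.3.2. Proof of Theorem 1.2.2(3).** For $\mu\in\hat{\mathfrak h}_{K,\mathbb C}$ in the Godement range, the cuspidal components of $\theta_K(\phi e^\mu)$ are sums of the terms
$$M(w)\,(\phi e^{\mu})_J^{\rm cusp},\qquad J\subset K,\quad wJ\subset I,\quad wK>0.\tag{6.2}$$
The terms in one double coset $W_{K'}wW_K$ are the cuspidal components of an Eisenstein series on $L_{K'}$. The intertwining operators involved factor into intertwining operators of Levi subgroups.

All these finite dimensional objects are meromorphic in $\mu$ ([La], [BL]), and are regular on the unitary axis when $\phi$ is cuspidal. Modulo $\delta$, the points $\mu_y$ fill an open subset of that axis as $(\kappa,y)$ varies. With (F2), it follows that (6.2) at $\mu=\mu_y$ is a system in the stated cases.

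Its leading part is the term $w=1$. It is tempered: on $\hat{\mathfrak h}_J$ the exponents of $\phi$ are negative combinations of the roots in $K$, and these roots are non-negative on $w^{-1}F_{wJ}$. By uniqueness, it equals $\mathbf E(\phi,y)$. ∎

## 7. On the cuspidal subspace

### 7.1. Poincaré series

Let $h\in F_J$. For $d>0$, let $\hat U_{h,d}\subset\hat U_J$ be the closed subgroup attached to the roots, real or imaginary, with $\beta(h)\ge d$. For $d\geq0$, define $\hat U_{h,d+}$ by $\beta(h)>d$, so that $\hat U_{h,0+}=\hat U_J$.

The quotient $\hat U_{h,d}/\hat U_{h,d+}$ is a finite dimensional rational representation of $L_J\subset\hat G$. Its characters $\eta$ that are trivial on integral points form a lattice in the dual. Call $\eta$ *semi-stable* if the Zariski closure of its $L_J$-orbit does not contain $0$.

Let $\varphi$ be a bounded measurable function of level $\kappa$ on $(\hat\Gamma\cap\hat U_J)\backslash X^r$. Assume it has compact support modulo the center, and that $\varphi(ux)=\eta(u)\varphi(x)$ for $u\in\hat U_{h,d}$. Its *Poincaré series* is
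$$P(\varphi)(x)=\sum_{\gamma\in(\hat\Gamma\cap\hat U_J)\backslash\hat\Gamma}(e^{\rho(H_J)}\varphi)(\gamma x).$$
It lies in $L^2_\kappa$ by Lemma 2.2.1. By unfolding, $\Psi$ is orthogonal to all such series exactly when its Fourier coefficient $\Psi_\eta$ along $\hat U_{h,d}$ vanishes.

### 7.2. Proof of Theorem 1.2.4

**7.2.1. Step 1: cuspidality.** Let $\eta$ be semi-stable. To see that $(\theta_K\varphi')_\eta=0$ for all $K$ and $\varphi'$, it suffices to show that $\eta$ is non-trivial on $\hat U_{h,d}\cap\gamma^{-1}\hat U_K\gamma$ for every $\gamma$. As $P_J$ preserves semi-stability, the Bruhat decomposition reduces us to $\gamma=w\in W$.

Take $h'\in w^{-1}F_K$. The intersection contains the root spaces with $\beta(h)=d$ and $\bar\beta(h'-h)\ge0$. If $\eta$ vanished on all of them, its weights would lie in an open half-space, and it would not be semi-stable. Hence $P(\varphi)$ is cuspidal.

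**7.2.2. Step 2: exhaustion.** Let $\Psi\ne0$ be cuspidal. Its averages over $\hat U_{h,d+}$ tend to $\Psi$ as $d\to\infty$. So the set of pairs $(h,d)\in\bar F_\emptyset\times[0,\infty)$ with non-zero average is non-empty. This set is closed, since $\hat U_{h',d'+}\supset\hat U_{h,d+}$ for $(h',d')$ near $(h,d)$. Choose a pair in it with $d$ minimal. Cuspidality gives $d>0$, and Fourier expansion gives a character $\eta$ with $\Psi_\eta\neq0$.

Suppose $\eta$ is not semi-stable. By Kempf [Ke], it is contracted by a rational cocharacter of $L_J$. The group $L_J(\mathbb Z)$ is transitive on rational Borel subgroups. After conjugating by it, $\eta$ is therefore supported on roots with $\bar\beta(v)<0$, for a vector $v$ that is dominant for $J$.

For small $\epsilon>0$, the point $h'=h+\epsilon v$ lies in the closed alcove, and $\eta$ is trivial on $\hat U_{h',d}\subset\hat U_{h,d}$. So $\Psi$ has non-zero average over $\hat U_{h',d}$. This group equals $\hat U_{h',d'+}$ for some $d'<d$, contradicting minimality. Thus $\eta$ is semi-stable, and $\Psi$ is not orthogonal to its Poincaré series.

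**7.2.3. Step 3: non-vanishing.** Take $h$ with all $\alpha_i(h)$ equal to $d$, so that $\hat U_{h,d}=\hat U_\emptyset$. Let $\eta$ be non-trivial on every simple root group. Write $\delta=\sum d_i\alpha_i$, with all $d_i>0$. Then $\sum d_i\bar\alpha_i=0$, so $\eta$ is semi-stable.

From $w\delta=\delta$ we get $\sum d_i({\rm ht}(w\alpha_i)-1)=0$. If $w\ne1$, some $w\alpha_i$ is negative, so another has height at least two. The character $\eta$ is trivial on that root group, and so the cell of $w$ contributes nothing to $P(\varphi)_\eta$. In the identity cell, only central elements contribute. Hence $\varphi\mapsto P(\varphi)$ is a non-zero multiple of an isometry, and it embeds a copy of $L^2(\mathcal A)$ in $L^2_{\kappa,\rm cusp}$. ∎

## References

[Be] J. Bernstein, *On the support of Plancherel measure*, J. Geom. Phys. 5 (1988).

[BL] J. Bernstein and E. Lapid, *On the meromorphic continuation of Eisenstein series*, J. Amer. Math. Soc. 37 (2024).

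[BK] A. Braverman and D. Kazhdan, *Representations of affine Kac–Moody groups over local and global fields: a survey of some recent results*, arXiv:1205.0870.

[Co] J. M. Cook, *Convergence to the Møller wave-matrix*, J. Math. and Phys. 36 (1957).

[De] P. Delorme, *On the spectral theorem of Langlands*, preprint (2020).

[EK] P. Etingof and A. Kirillov Jr., *On the affine analogue of Jack and Macdonald polynomials*, Duke Math. J. 78 (1995).

[G1] H. Garland, *The arithmetic theory of loop groups*, Publ. Math. IHÉS 52 (1980).

[G2] H. Garland, *Certain Eisenstein series on loop groups: convergence and the constant term*, in Algebraic Groups and Arithmetic, Tata Inst. (2004).

[G3] H. Garland, *Absolute convergence of Eisenstein series on loop groups*, Duke Math. J. 135 (2006).

[G4] H. Garland, *Eisenstein series on loop groups: Maass–Selberg relations*, parts 1–4 (2007).

[GMP] H. Garland, S. D. Miller and M. Patnaik, *Entirety of cuspidal Eisenstein series on loop groups*, Amer. J. Math. 139 (2017).

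[Ke] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).

[La] R. P. Langlands, *On the functional equations satisfied by Eisenstein series*, Lecture Notes in Math. 544 (1976).

[Li] D. Liu, *Eisenstein series on loop groups*, Trans. Amer. Math. Soc. 367 (2015).

[LZ] D. Liu and Y. Zhu, *Theta lifting for loop groups*, arXiv:1808.05005.

[MW] C. Mœglin and J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge Tracts in Math. 113 (1995).

[MP] A. Moy and G. Prasad, *Unrefined minimal K-types for p-adic groups*, Invent. Math. 116 (1994).

[PS] M. Patnaik and P. Satpathy, *Borel–Serre type bordifications and canonical pairs for loop groups*, arXiv preprint (2025).

[SV] Y. Sakellaridis and A. Venkatesh, *Periods and harmonic analysis on spherical varieties*, Astérisque 396 (2017).
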